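\documentclass[a4paper,oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\qua}{\mathbf{q}}
\newcommand{\map}{\mathbf{m}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\psd}{p_{\mathrm{sd}}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title{No percolation below the self-dual point for the random-cluster model
on the uniform infinite planar map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the random-cluster model with cluster weight $q \geq 1$ on a fixed
realization of the uniform infinite planar map (UIPM). We prove that almost
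surely, there is no infinite cluster for $p < \sqrt q/(1+\sqrt q)$. In
particular, the quenched Ising model on the UIPM has a unique Gibbs measure at
every temperature above Onsager's. The proof rests on a ``sliding'' process,
which turns a map into its dual by local moves and preserves the uniform
measure. We also show that the cluster size does not have an exponential tail
at the self-dual point. Percolation immediately above that point remains open.
\end{abstract}

\section{Introduction}

\subsection{Background and motivations}

Planar duality often predicts where a phase transition takes place. For the
random-cluster model with parameters $p \in (0,1)$ and $q \geq 1$, it exchanges
$p$ with the value $p^*$ given by $pp^* = q(1-p)(1-p^*)$, and its fixed point is
\[
\psd = \frac{\sqrt q}{1+\sqrt q}.
\]
On $\mathbb{Z}^2$, the identity $p_c=\psd$ consists of two quite different
inequalities. For $q=1$, the bound $p_c \geq \psd$ is due to Harris \cite{Ha},
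and the converse to Kesten \cite{Ke}. For general $q$, the first bound follows
from an argument of Zhang (see \cite[Chapter 6]{Gr}), and the second one is a
theorem of Beffara and Duminil-Copin \cite{BDC}.

A model can be placed on a random planar map in two ways. In the \emph{annealed}
setting, each map is weighted by its partition function. Exact solutions are then
available, starting with that of Kazakov \cite{Ka} for the Ising model, and
Berestycki and Da Silva \cite{BDS} have shown that the self-dual point is
critical. In the \emph{quenched} setting, which is ours, the map is drawn
uniformly and then frozen. Its geometry acts as a disorder. Quenched Ising and
Potts models on random maps have been simulated since the 1990s
\cite{BHJ,JJ,JW}, but no exact solution is known.

The two settings agree for $q=1$, where thresholds can be computed by peeling, as
Angel \cite{An} did for triangulations. The uniform infinite planar map (UIPM)
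has the same law as its dual, and M\'enard and Nolin \cite{MN} proved that its
bond percolation threshold is $1/2$. It is natural to expect that
$p_c(q)=\psd$ on the UIPM for every $q \geq 1$. To our knowledge, the only bounds
available so far are those obtained by comparison with $q=1$, namely
$1/2 \leq p_c(q) \leq q/(1+q)$.

\bigskip

Already the analogue of Harris' bound is problematic. One has to rule out the
coexistence of an infinite open cluster and an infinite dual cluster. The
arguments of Zhang and of Sheffield \cite{Sh} require a measure that is both
symmetric and positively associated. For independent random couplings on
$\mathbb{Z}^2$, the averaged measure has both properties, see Chayes and Shtengel
\cite{CS}. On the UIPM, positive association holds only given the map, while
symmetries hold only after averaging over the map. Nothing obvious prevents the
geometry from favoring open edges along a one-ended tree, and dual edges along
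the complementary tree, in the manner of the examples of H\"aggstr\"om and Mester
\cite{HM}.

Recent non-coexistence results do not cover this situation. The theorem of
Glazman, Harel and Zelesko \cite{GHZ} needs no symmetry of the graph, but it
compares the two colors on one and the same graph. Klausen and Kravitz \cite{KK},
and Tim\'ar \cite{Ti} for unimodular maps, dispense with positive association,
but they exclude coexistence only in half-planes.

\subsection{Organization of the paper and main results}

Section \ref{tools} presents maps as gluings of squares, and collects what we
need about the UIPM and about random-cluster measures.

\bigskip

In Section \ref{sliding}, we introduce a ``sliding process''. We cut a
quadrangulation along a set of edges, and we glue it back with a shift of one
step. As this set grows, the associated map is gradually changed into its dual,
and it stays uniformly distributed throughout. Cutting and shifting also appear
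in the slit-slide-sew bijections of Bettinelli \cite{Be}. We use the process as a
family of canonical paths, a method applied to quadrangulations by Caraceni and
Stauffer \cite{CaS}. The point here is that the congestion does not grow with the
size of the map.

\bigskip

In Section \ref{tripods}, we consider the event that three distant regions are
joined by an open tripod with a given orientation. We bound the effect of duality
on its probability by a derivative in $p$, in the spirit of Aizenman and Grimmett
\cite{AG}. In Section \ref{derivation}, we show that if coexistence held on an
interval of values of $p$, then this orientation would be a function of the map,
insensitive to $p$, and reversed by duality. These facts are incompatible, and we
obtain our main result.

\begin{theorem} \label{main}
Let $q \geq 1$. For almost every realization of the UIPM, and every
$p<\sqrt q/(1+\sqrt q)$, the wired random-cluster measure with parameters $(p,q)$
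has almost surely no infinite cluster. In other words,
\[
p_c(q) \geq \frac{\sqrt q}{1+\sqrt q}.
\]
\end{theorem}

By the Edwards--Sokal coupling (see \cite{GHM}), the $q$-state Potts model with
weights $\exp(J\sum_{uv} \mathbf 1_{s_u=s_v})$ therefore has a unique Gibbs
measure on the UIPM for all $J<\log(1+\sqrt q)$. For the Ising model in its usual
normalization, the critical inverse temperature is at least
$\frac12 \log(1+\sqrt2)$.

We do not prove that $p_c(q) \leq \psd$. The next, much simpler, statement shows
that this inequality would follow from exponential decay throughout the
subcritical phase. We write $|C|$ for the number of vertices in the cluster of
the root.

\begin{theorem} \label{tail}
Let $q \geq 1$ and $p \geq \psd$. Under the wired measure, averaged over the
UIPM, one has $P(|C| \geq k) \geq k^{-4-o(1)}$ as $k \to \infty$.
\end{theorem}

\section{Main tools} \label{tools}

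\subsection{Gluings of squares and planar maps}

Take $n$ labeled squares, whose corners are alternately black and white. Let $S$
be the set of their $4n$ labeled sides, oriented counterclockwise, and let
$\sigma h$ be the side that follows $h$ in its square. A side has the color of
its origin. A \emph{gluing} is an involution $\alpha$ of $S$, exchanging black and
white sides, such that identifying each $h$ with the reverse of $\alpha h$
produces a sphere. We denote by $\G_n$ the set of gluings.

A gluing defines a quadrangulation $\qua(\alpha)$. Its edges are the pairs
$\{h,\alpha h\}$, and its vertices are the cycles of
\[
\nu=\sigma\alpha,
\]
each cycle listing the sides with a given origin. The black diagonals form a planar
map $\map(\alpha)$ with $n$ edges, which we identify with the squares. The white
diagonals form its dual. Set
\[
\alpha^*=\sigma\alpha\sigma^{-1}=\nu\alpha\nu^{-1}.
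\]
Then $\sigma$ is an orientation-preserving isomorphism from $\qua(\alpha)$ to
$\qua(\alpha^*)$, which preserves each square and exchanges the colors. Hence
$\map(\alpha^*)$ is the dual of $\map(\alpha)$.

A uniform gluing, rooted at a uniform black side, gives a uniform rooted map with
$n$ edges. There are $m_n = 2\cdot 3^n (2n)!/(n!\,(n+2)!)$ such maps \cite{Tu},
and $|\G_n| = 2^{n-1}(n-1)!\,m_n$. Since $m_{n+1} \leq 12 m_n$,
\begin{equation} \label{count}
|\G_{n+1}| \leq 24 n\, |\G_n|.
\end{equation}

For two sides $x,y$, let $d_\alpha(x,y)$ be the distance between their origins in
$\qua(\alpha)$. Let $V_R(x)$ be the number of black sides $y$ with
$d_\alpha(x,y) \leq R$. Two squares are \emph{adjacent} if they are glued along a
side, and connectedness of sets of squares refers to this relation. We write
$X_r(x)$ for the set of squares that can be reached from the square of $x$ in at
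most $r$ adjacency steps. This set is the same for $\alpha$ and $\alpha^*$.

\subsection{The infinite-volume limit}

Uniform rooted quadrangulations converge locally to the uniform infinite planar
quadrangulation $\qua_\infty$, which is locally finite and one-ended \cite{Kr}.
Its black diagonals form the UIPM $\map_\infty$ \cite{MN}, and its white diagonals
form a map with the same law. We denote the root side by $o$. As a local limit of
uniformly rooted graphs, $\qua_\infty$ satisfies the mass transport principle on
black sides \cite{AL}.

The ball of radius $R$ in $\qua_\infty$ has $R^{4+o(1)}$ vertices, all of degree
$R^{o(1)}$ \cite{CD,BC}. Thus, with probability tending to $1$,
\begin{equation} \label{growth}
V_R(o) \leq R^{4+o(1)}.
\end{equation}
It follows that
\begin{equation} \label{doubling}
c_0 := \limsup_{R \to \infty} E\Big[\big(V_R(o)/V_{25R}(o)\big)^2\Big] > 0.
\end{equation}
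Indeed, otherwise the ratios $V_{25R}(o)/V_R(o) \geq 1$ would tend to infinity in
probability. So would $\frac1j \log V_{25^j}(o)$, contradicting \eqref{growth}.

Finally, uniform maps are \emph{hyperfinite}. That is, for every $\varepsilon>0$,
there is $K$ such that for $n$ large, one can remove a set $F$ of edges with
$E|F| \leq \varepsilon n$, and leave only components with at most $K$ edges. To see
this, remove the edges having an endpoint of large degree, which are rare by local
convergence, and apply the planar separator theorem \cite{LT}. In particular,
$\map_\infty$ is amenable in the sense of \cite[Section 8]{AL}.

\subsection{Random-cluster measures}

We fix $q \geq 1$ from now on. On a finite graph, the measure $\phi_p$ gives to a
configuration $\omega$ with $|\omega|$ open edges and $k(\omega)$ clusters a weight
proportional to $(p/(1-p))^{|\omega|} q^{k(\omega)}$. On $\map(\alpha)$, we denote
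it by $\phi_{\alpha,p}$. We use the following standard facts \cite{Gr,GHM}.

\begin{itemize}
\item The measure $\phi_p$ satisfies the FKG inequality and is stochastically
increasing in $p$. For every event $T$,
\begin{equation} \label{russo}
\sum_e \Cov(\mathbf 1_T,\omega_e) = p(1-p)\,\partial_p \phi_p(T).
\end{equation}
\item Conditioning an edge to be open (resp.\ closed) amounts to contracting
(resp.\ deleting) it. Given all other edges, it is open with a probability between
$p/(p+q(1-p))$ and $p$ (finite energy).
\item The dual of a configuration with law $\phi_{\alpha,p}$ has law
$\phi_{\alpha^*,p^*}$.
\item On an infinite, locally finite graph, the free and wired measures
$\phi^0_p \preceq \phi^1_p$ are monotone limits of finite-volume measures, and they
are tail trivial.
\end{itemize}

The next lemma adapts three classical arguments to the UIPM.

\begin{lemma} \label{basic}
The following holds on $\map_\infty$.
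\begin{itemize}
\item[(i)] There is a constant $p_c=p_c(q)$ such that almost surely, the
$\phi_p^1$-probability that an infinite cluster exists is $0$ for $p<p_c$, and $1$
for $p>p_c$.
\item[(ii)] For Lebesgue-almost every $p$, one has $\phi_p^0=\phi_p^1$ almost
surely. For such $p$, a uniformly rooted uniform gluing, equipped with
$\phi_{\alpha,p}$, converges locally to $\qua_\infty$ equipped with $\phi^1_p$.
\item[(iii)] For $p>p_c$, almost surely under $\phi^1_p$, the open subgraph has
exactly one infinite component after the removal of any finite set of vertices.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \cite{CMM}, $\qua_\infty$ is obtained by Schaeffer's rule from a labeled
tree made of i.i.d.\ blocks along a spine. A block consists of two finite trees,
labeled relative to their spine vertex, and of the label increment along the next
spine edge. The color classes are the vertices with even and with odd labels, and
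an independent coin decides which one is black. Labels are unbounded below on both
sides of the spine, so that altering finitely many blocks modifies $\qua_\infty$
in a finite region only.

Let $E_0$ (resp.\ $E_1$) be the event that $\phi_p^1$ percolates on the even
(resp.\ odd) map. Percolation is insensitive to finite modifications of a graph.
Hence $E_0$ and $E_1$ are invariant under finite permutations of the blocks, and
they are trivial by the Hewitt--Savage law. Changing the first spine increment
from $0$ to $1$ exchanges them, so they have the same probability. Tail triviality
and monotonicity in $p$ give (i).

(ii) Take $\varepsilon$, $K$ and $F$ as in the definition of hyperfiniteness. Let
$\mu^0$ be the random-cluster measure on the map with $F$ deleted. Let $\mu^1$ be
the measure obtained when, in addition, all endpoints of edges of $F$ are
identified. The logarithm of the ratio of their partition functions stays in an
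interval of length $2|F|\log q$. Differentiating it in $t=\log(p/(1-p))$, we get
\[
\int_{t_1}^{t_2} \sum_{e \notin F} \big(\mu^1(\omega_e)-\mu^0(\omega_e)\big)\,dt
\leq 2|F| \log q.
\]
Each summand is at least the difference between the wired and free probabilities
of $e$ in the ball of radius $K+1$ around $e$. Averaging and letting
$n \to \infty$, we obtain, for the root edge $e$,
\[
\int_{t_1}^{t_2} E\big[\phi_p^1(\omega_e)-\phi^0_p(\omega_e)\big]\,dt
\leq \varepsilon\,(t_2-t_1+2\log q).
\]
The integrand therefore vanishes almost everywhere. By mass transport, the two
ordered measures then have the same marginal at every edge, so they coincide. The
local convergence follows by comparison of boundary conditions.

(iii) This is the argument of Burton and Keane \cite{BK}. The number $N$ of infinite
clusters does not depend on the root. Approximate $\{N=j\}$ by a local event, seen
from the root and from the endpoint of a long random walk. Tail triviality then
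shows that $N$ is constant given the map. By finite energy, $N \in \{1,\infty\}$,
and if $N=\infty$, some cluster has at least three ends with positive probability.
This is impossible for an invariant percolation on an amenable unimodular graph
\cite[Section 8]{AL}. So $N=1$. The statement follows by closing the edges incident
to the given finite set, using finite energy again.
\end{proof}

\section{Sliding process} \label{sliding}

Let $\alpha \in \G_n$, and let $A \subset S$ be a union of edges of $\qua(\alpha)$.
For $h \in A$, let $\nu_A h$ be the first element of $A$ in the sequence
$\nu h,\nu^2 h,\ldots$ For $h \notin A$, let $\nu_A h=h$. We define
\[
\alpha_A = \nu_A\, \alpha\, \nu_A^{-1}.
\]
Note that $\alpha_\emptyset=\alpha$ and $\alpha_S=\alpha^*$.

\begin{lemma} \label{slide}
\begin{itemize}
\item[(i)] The involution $\alpha_A$ belongs to $\G_n$, and it agrees with $\alpha$
outside $A$. For fixed $A$, the map $\alpha \mapsto \alpha_A$ is a bijection of the
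set of gluings that preserve $A$.
\item[(ii)] One has $d_{\alpha_A} \leq 3d_\alpha+2$ and
$d_\alpha \leq 3 d_{\alpha_A}+2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be the subgraph of $\qua(\alpha)$ formed by the edges in $A$. Cutting the
sphere along $H$ gives a surface, possibly disconnected, whose boundary consists of
the sides in $A$. The side following $h$ on this boundary is $s(h)=\nu_A\alpha h$,
the first element of $A$ among $\sigma h,\nu\sigma h,\nu^2\sigma h,\ldots$ The
permutation $s$ of $A$ exchanges the colors, and it depends only on the restriction
of $\alpha$ to $S \setminus A$. On $A$, we have $\alpha_A=s\alpha s^{-1}$. Thus
$\alpha_A$ exchanges the colors, and $\alpha$ can be recovered from it.

The same formula says that $\alpha_A$ is obtained by attaching the cut surface back
to $H$, with $s(h)$ taking the place of $h$. This rotation of the boundary circles
extends to a homeomorphism of the cut surface, so the result is again a sphere.
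This proves (i).

In this description, the two quadrangulations have the same vertices, and both
contain $H$. Each corner of a square either stays at its vertex, or moves along one
edge of $H$. Hence the endpoints of an edge of one quadrangulation are at distance
at most $3$ in the other one, and (ii) follows.
\end{proof}

We now describe one step of the process. Write $\beta=\alpha_A$, and let
$e=\{h,\bar h\}$ be an edge not in $A$, with $h$ black. Set
\[
k=\nu_{A \cup e}\,h, \qquad \bar k=\nu_{A \cup e}\,\bar h, \qquad
\tau=(h\;k)(\bar h\;\bar k),
\]
where $(h\;h)$ is the identity. The permutation $\nu_{A\cup e}$ is obtained from
$\nu_A$ by inserting $h$ just before $k$, and $\bar h$ just before $\bar k$. Thus
$\nu_{A \cup e}=\tau\nu_A$, and
\begin{equation} \label{step}
\alpha_{A \cup e}=\tau\beta\tau.
\end{equation}
Since $\alpha$ and $\beta$ agree outside $A$, the side $k$ is also the first element
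of $A \cup e$ among $(\sigma\beta)^j h$, $j \geq 1$. In particular, $h$ and $k$ have
the same origin in $\qua(\beta)$. The same holds for $\bar h$ and $\bar k$.

\bigskip

To interpret \eqref{step}, consider a gluing $\gamma$ and two distinct sides $g,g'$
with the same origin. To \emph{insert a square at $(g,g')$}, take a new square with
consecutive sides $a,b,c,d$, where $a$ has the color of $g$, and glue these sides to
$\gamma g$, $g$, $\gamma g'$, $g'$ respectively. This splits the common origin into
two vertices, and no other vertex is split or merged. The result is therefore a
sphere.

The new square can be folded away in two manners. Folding $a$ onto $b$ and $c$ onto
$d$ gives back $\gamma$. Folding $b$ onto $c$ and $d$ onto $a$ gives
$(g\;g')\gamma(g\;g')$. If $g$ is black, the new edge of the map comes from splitting
a vertex: the first folding contracts it, and the second one deletes it. If $g$ is
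white, the new edge is drawn across a face: the first folding deletes it, and the
second one contracts it, unless it is a loop. In that last case, the second folding
disconnects $g$ from $g'$.

There are now three cases.
\begin{itemize}
\item[(1)] If $k=h$ and $\bar k=\bar h$, then $\alpha_{A \cup e}=\beta$.

\item[(2)] If exactly one of the two transpositions is nontrivial, we insert a square
at the corresponding pair of sides. We obtain $\gamma \in \G_{n+1}$, whose two
foldings are $\beta$ and $\tau\beta\tau$.

\item[(3)] If both are nontrivial, we insert a square at $(h,k)$, and then a second
one at $(\bar h,\bar k)$. We obtain $\gamma \in \G_{n+2}$. The two new squares are
adjacent, because $\bar h$ is glued to the first one when the second one is inserted.
Folding both in the first manner gives $\beta$. Folding commutes with relabeling the
old sides, so folding both in the second manner gives $\tau\beta\tau$.
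\end{itemize}

No loop is contracted in these foldings, since $\tau\beta\tau$ is connected by Lemma
\ref{slide}. We give the new squares the labels $n+1$ and $n+2$, and we label their
sides by a fixed rule. We have proved the following.

\begin{lemma} \label{minor}
In cases (2) and (3), each of $\map(\alpha_A)$ and $\map(\alpha_{A \cup e})$ is
obtained from $\map(\gamma)$ by deleting or contracting the new edges, no loop being
contracted. On the old sides, $d_\beta \leq d_\gamma \leq d_\beta+4$. A given
$\gamma$ arises from at most two quadruples $(\beta,h,k,\bar k)$.
\end{lemma}

For the last two assertions, note that each insertion increases distances by at most
$2$. Moreover, once the color of the split vertex is known, the insertion can be
undone and its position read off.

\section{Oriented tripods} \label{tripods}

\subsection{Definition and duality}

Let $W=(W_1,W_2,W_3)$ be three disjoint connected sets of squares, and let $\omega$
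be a configuration on $\map(\alpha)$. Consider the black vertices, the open edges
outside $W_1 \cup W_2 \cup W_3$, and the first and last thirds of each edge of
$W_1 \cup W_2 \cup W_3$. We call these thirds \emph{stubs}. Thicken this graph
slightly, into an oriented surface.

A \emph{tripod for $W$} is an embedded letter Y in this surface, whose $i$th leg ends
at the tip of a stub of $W_i$. Its sign is $+$ if the legs $1,2,3$ leave the center in
counterclockwise order, and $-$ otherwise. Let $T^\pm(W)$ be the event that there is
a tripod with sign $\pm$. If the sets $W_i$ are not disjoint, both events are empty
by convention.

These two events are increasing. They are unaffected by deleting a closed edge, or by
contracting an open edge that is not a loop, outside the sets $W_i$. Indeed, these
operations do not change the thickened surface. \emph{Dual tripods} are defined in the
same way from the white vertices and the dual configuration.

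\begin{lemma} \label{theta}
In any configuration, a tripod and a dual tripod for $W$ have opposite signs.
\end{lemma}

\begin{proof}
The two tripods are disjoint. Their $i$th endpoints can be joined by an arc inside
$W_i$, running through centers of squares and midpoints of sides. These three arcs are
disjoint, and they meet the tripods only at their endpoints. We obtain three
internally disjoint arcs between two points of the sphere. Their cyclic orders at the
two points are opposite.
\end{proof}

\subsection{A differential inequality}

A \emph{marked gluing} is a gluing with three black sides $x_1,x_2,x_3$, usually
omitted from the notation. For a function $F$ of marked gluings, we write
\[
\langle F \rangle_n=\frac1{2n\,|\G_n|}\sum_{\alpha \in \G_n}\;
\sum_{x_1,x_2,x_3} F(\alpha,x_1,x_2,x_3).
\]
For $R \geq 6$, we introduce two weights:
\[
\rho_R=\frac{\mathbf 1\{d(x_1,x_2) \leq R,\ d(x_1,x_3) \leq R\}}{V_{25R}(x_1)^2},
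\qquad
\kappa_R=\frac{\mathbf 1\{d(x_1,x_2) \leq 4R,\ d(x_1,x_3) \leq 4R\}}{V_{8R}(x_1)^2}.
\]
When $\kappa_R>0$, one has $V_{8R}(x_1) \geq V_{4R}(x_i)$ for each $i$. Consequently,
\begin{equation} \label{marginal}
\text{the sum of $\kappa_R$ over any two of the marks is at most $1$,}
\end{equation}
and, for $K \leq 4R$ and $i \neq j$,
\begin{equation} \label{far}
\limsup_{n \to \infty}\,\big\langle \kappa_R\, \mathbf 1\{d(x_i,x_j) \leq K\}
\big\rangle_n \leq E\big[V_K(o)/V_{4R}(o)\big]
\underset{R \to \infty}{\longrightarrow} 0 .
\end{equation}
The distance bounds of Lemmas \ref{slide} and \ref{minor} give, with the same marks,
\begin{equation} \label{weights}
\rho_R(\alpha) \leq \kappa_R(\alpha_A) \qquad \text{and} \qquad
\rho_R(\alpha) \leq 25\,\kappa_R(\gamma).
\end{equation}
Here we use that $3R+6 \leq 4R$, that $24R+2 \leq 25R$, and that $\gamma$ has at most
four new black sides.

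\bigskip

Fix $r \geq 1$, write $X_r=(X_r(x_1),X_r(x_2),X_r(x_3))$, and set
\[
f_p(\alpha)=\phi_{\alpha,p}\big(T^+(X_r)\big).
\]
Call an edge of $\qua(\alpha)$ \emph{protected} if it borders a square of some
$X_r(x_i)$, and let $\Pi \subset S$ be the union of the protected edges. Any gluing
that agrees with $\alpha$ on $\Pi$ has the same sets $X_r(x_i)$ and $\Pi$. We slide
along all other edges, and define
\[
\alpha^\sharp=\alpha_{S \setminus \Pi}.
\]
By Lemma \ref{slide}, $\alpha \mapsto \alpha^\sharp$ is a bijection of $\G_n$ for fixed
marks.

\begin{proposition} \label{inequality}
Let $I \subset (0,1)$ be a compact interval. There is a constant $C_0$, depending only
on $I$ and $q$, such that for all $p \in I$ and all $n$, $r$ and $R \geq 6$,
\[
\big\langle \rho_R\, |f_p(\alpha)-f_p(\alpha^\sharp)| \big\rangle_n \leq
C_0 \Big( \langle \kappa_R\, \partial_p f_p\rangle_{n+1}
+\langle \kappa_R\, \partial_p f_p\rangle_{n+2} \Big).
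\]
\end{proposition}

\begin{proof}
We first bound the effect of one step, when $A$ and $e$ are unprotected. The gluing
$\gamma$ of Lemma \ref{minor} agrees with $\alpha$ on $\Pi$. It therefore has the same
sets $X_r(x_i)$, and its new squares lie outside these sets. Write $T=T^+(X_r)$, and
\[
c_g(\gamma)=\Cov_{\phi_{\gamma,p}}(\mathbf 1_T,\omega_g) \geq 0.
\]
Let $t$ be the conditional probability of $T$ under $\phi_{\gamma,p}$, given the states
of the new edges. This is an increasing function of these states. By Lemma
\ref{minor}, both $f_p(\alpha_A)$ and $f_p(\alpha_{A \cup e})$ are values of $t$.

Let $\delta>0$ be a lower bound, uniform in $p \in I$, for the conditional probability
of either state of an edge. Every nontrivial increasing event depending on one or two
edges has covariance at least $\delta^3$ with the state of one of them. This is checked
directly, the possible events being that a given edge is open, that both are open, and
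that at least one is open. By FKG, the covariance with the other edge is nonnegative.
Applying this to the events $\{t>u\}$, and integrating over $u$ between $\min t$ and
$\max t$, we get
\begin{equation} \label{onestep}
|f_p(\alpha_A)-f_p(\alpha_{A \cup e})| \leq
\delta^{-3} \sum_{g \text{ new}} c_g(\gamma).
\end{equation}

Now add the unprotected edges to $A$ one at a time, in uniformly random order. Let
$\pi(A)$ be the probability that the edges preceding $e$ are exactly those of $A$. It
depends only on $n$, $|A|$ and $|\Pi|$. By the triangle inequality,
\[
|f_p(\alpha)-f_p(\alpha^\sharp)| \leq
\sum_{e}\sum_{A}\pi(A)\,|f_p(\alpha_A)-f_p(\alpha_{A \cup e})|.
\]
We multiply by $\rho_R(\alpha)$, sum over $\alpha$, and use \eqref{weights} and
\eqref{onestep}. We then change variables from $(\alpha,A,e)$ to $(\beta,A,e)$, where
$\beta=\alpha_A$. This is injective and preserves $\Pi$. For fixed $\beta$ and $e$, the
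weights $\pi(A)$ add up to $1$ over all unions $A$ of unprotected edges of
$\qua(\beta)$ other than $e$. Each quadruple $(\beta,h,k,\bar k)$ thus receives a total
weight at most $1$. By Lemma \ref{minor}, for fixed marks,
\begin{multline*}
\sum_{\alpha \in \G_n}\rho_R\,|f_p(\alpha)-f_p(\alpha^\sharp)| \\
\leq \frac{50}{\delta^{3}} \bigg(\sum_{\gamma \in \G_{n+1}}\kappa_R\,c_{n+1}
+\sum_{\gamma \in \G_{n+2}}\kappa_R\,(c_{n+1}+c_{n+2})\,
\mathbf 1\{n+1 \text{ adjacent to } n+2\}\bigg).
\end{multline*}

Finally, we sum over the marks, allowing them on the new squares in the right-hand
side. The resulting sums are invariant under relabeling the squares. In the first one,
we can therefore replace $c_{n+1}$ by $\frac1{n+1}\sum_g c_g$. A square has at most
four neighbors, so in the second one, the factor multiplying $\kappa_R$ can be replaced
by the upper bound $\frac{8}{(n+1)(n+2)}\sum_g c_g$. Dividing by $2n|\G_n|$ and using
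\eqref{count}, we find
\[
\big\langle \rho_R\, |f_p(\alpha)-f_p(\alpha^\sharp)| \big\rangle_n \leq
\frac{50}{\delta^3}\Big(24\,\Big\langle \kappa_R \sum_g c_g\Big\rangle_{n+1}
+8\cdot 24^2\,\Big\langle \kappa_R \sum_g c_g\Big\rangle_{n+2}\Big).
\]
We conclude with \eqref{russo}.
\end{proof}

\section{The random-cluster model on the UIPM} \label{derivation}

In this section, we prove Theorems \ref{main} and \ref{tail}. Until the end of Section
\ref{contradiction}, we assume for contradiction that $p_c<\psd$. We choose
$p_1 \in (p_c,\psd)$ satisfying Lemma \ref{basic}(ii), and we set $I=[p_1,p_1^*]$. This
interval has positive length, and it is stable under $p \mapsto p^*$.

\subsection{Tripods under coexistence}

Let $r \leq L$, and let $B_i$ be the set of black corners of the squares of $X_L(x_i)$.
Let $G_{r,L}$ be the increasing event that the sets $X_L(x_i)$ are disjoint, and that
there is an open tree made of three paths from a common vertex such that, for each $i$,
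\begin{itemize}
\item the $i$th path ends at a corner of a square of $X_r(x_i)$,
\item the other two paths avoid $B_i$.
\end{itemize}

Call $W$ \emph{$(r,L)$-admissible} if each $W_i$ is connected and
$X_r(x_i) \subset W_i \subset X_L(x_i)$. On $G_{r,L}$, stop the $i$th path at the first
corner of $W_i$ that it meets, and extend it along a stub. This gives a tripod for $W$,
whose sign is the same for all admissible $W$. We set
\[
b_{r,L}(\alpha)=\phi_{\alpha,p_1}(G_{r,L}^c)+\phi_{\alpha^*,p_1}(G_{r,L}^c).
\]

\begin{lemma} \label{exist}
There is a sequence $\varepsilon_r \to 0$ such that for all $L \geq r$,
\[
\limsup_{R \to \infty}\,\limsup_{n \to \infty}\,
\langle \kappa_R\, b_{r,L}\rangle_n \leq \varepsilon_r.
\]
\end{lemma}

\begin{proof}
We treat the first term of $b_{r,L}$. The second one is handled identically, on the
white map. The event $G_{r,L}$ is an increasing union of local events. By Lemma
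\ref{basic}(ii), it is thus enough to bound the mass of its complement on
$\qua_\infty$, with $x_1=o$ and with $x_2,x_3$ weighted by $\kappa_R$. By
\eqref{marginal} and mass transport, the law of the map and configuration seen from each
$x_i$ is then bounded by their law seen from $o$.

Let $\C$ be the infinite cluster. By Lemma \ref{basic}(iii), $\C \setminus B_i$ has a
unique infinite component $\C_i$, and $F_i=\C \setminus \C_i$ is finite. Choose a finite,
nonempty, connected open subgraph $J_i$ of $\C_i$ that contains every vertex of $\C_i$
joined to $F_i$ by an open edge. This can be done in such a way that $F_i$, $J_i$ and
$X_L(x_i)$ lie within a distance of $x_i$ whose law is tight, uniformly in $R$. By
\eqref{far}, these three neighborhoods are disjoint, outside a set whose mass tends to
$0$ as $R \to \infty$.

Assume that they are disjoint. Then $J_1,J_2,J_3$ are contained in every $\C_i$. Each
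excursion into $F_i$ of an open path between two of them can be replaced by a path in
$J_i$. Hence $J_1,J_2,J_3$ lie in the same component of
$\C \setminus (F_1 \cup F_2 \cup F_3)$.

Assume moreover that each $X_r(x_i)$ has a corner in $\C$. There is then an open path
from $J_i$ to this corner, which stays in $F_i$ after its first vertex. Join the three
starting points by a minimal tree in the component above. The resulting tree realizes
$G_{r,L}$.

We can therefore take for $\varepsilon_r$ six times the probability that no corner of
$X_r(o)$ belongs to $\C$. This tends to $0$, since $p_1>p_c$.
\end{proof}

When $b_{r,L}$ is small, the sign of the tripods is determined by the marked map.

\begin{lemma} \label{rigid}
For every marked gluing $\alpha$ and all $r \leq L$, there is $\eta \in \{0,1\}$ such
that for all $p \in I$ and all $(r,L)$-admissible $W$,
\[
\big|\phi_{\alpha,p}(T^+(W))-\eta\big| \leq 6\,b_{r,L}(\alpha), \qquad
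\big|\phi_{\alpha^*,p}(T^+(W))-(1-\eta)\big| \leq 6\,b_{r,L}(\alpha).
\]
\end{lemma}

\begin{proof}
Write $b=b_{r,L}(\alpha)$. We can assume that $b \leq 1/6$. Let $a^\pm$ be the
$\phi_{\alpha,p_1}$-probability that $G_{r,L}$ is realized by a tree with sign $\pm$.
Then $a^++a^- \geq 1-b$, and $\phi_{\alpha,p}(T^\pm(W)) \geq a^\pm$ for $p \in I$.

Since $p^* \geq p_1$, a dual tripod for $W$ exists with $\phi_{\alpha,p}$-probability at
least $1-b$. By Lemma \ref{theta}, it prevents $T^+(W)$ and $T^-(W)$ from occurring
together. The FKG inequality gives $a^+a^- \leq b$. The smaller of $a^\pm$ is thus at
most $4b$, and the larger one is at least $1-5b$. Set $\eta=1$ if the larger one is
$a^+$, and $\eta=0$ otherwise.

Suppose for instance that $\eta=1$. For each $p \in I$, with probability at least $1-6b$,
there is a positive tripod and a dual tripod. By Lemma \ref{theta}, all tripods are then
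positive, and all dual tripods are negative. This gives the first bound. Applied at
$p^*$, it gives the second one. The case $\eta=0$ is symmetric.
\end{proof}

\subsection{Derivation of $p_c \geq \psd$} \label{contradiction}

It remains to compare $\alpha^\sharp$ with $\alpha^*$, which differ only near the marks.
Let $\varepsilon>0$. We choose, in this order:
\begin{itemize}
\item $r$ such that $\varepsilon_r<\varepsilon$,
\item $M$ such that $P(|X_{r+2}(o)|>M)<\varepsilon$,
\item $r' \geq r+2$ such that $\varepsilon_{r'}<\varepsilon q^{-12M}$, and such that with
probability greater than $1-\varepsilon$, every square sharing a vertex with a square of
$X_{r+2}(o)$ belongs to $X_{r'}(o)$,
\item $L \geq r'$ such that $P(|X_{r'}(o)|>L)<\varepsilon$.
\end{itemize}
We define $f_p$ and $\alpha^\sharp$ with this value of $r$, and we let $W_i=X_{r'}(x_i)$,
computed in $\alpha$. Call a marked gluing \emph{good} if the sets $X_{r'+1}(x_i)$ are
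disjoint and, for each $i$, one has $|X_{r+2}(x_i)| \leq M$, $|W_i| \leq L$, and $W_i$
contains every square sharing a vertex with $X_{r+2}(x_i)$.

By \eqref{doubling}, we can take $R$, and then $n$, arbitrarily large with
$\langle \rho_R \rangle_n \geq c_0/2$. By \eqref{marginal}, \eqref{far} and Lemma
\ref{exist}, we can also ensure that for the three sizes $n$, $n+1$ and $n+2$,
\begin{equation} \label{small}
\langle \kappa_R \mathbf 1_{\text{not good}}\rangle \leq 10\varepsilon, \qquad
\langle \kappa_R\, b_{r,L}\rangle \leq \varepsilon, \qquad
\langle \kappa_R\, b_{r',r'}\rangle \leq \varepsilon q^{-12M}.
\end{equation}

Let $\alpha$ be good, and write $A=S \setminus \Pi$ and $D=\bigcup_i X_{r+2}(x_i)$. We make
three observations.

\begin{itemize}
\item[(1)] \emph{The gluings $\alpha^\sharp$ and $\alpha^*$ agree on the sides of all
squares outside $D$.} An edge $\{\nu g,\nu\alpha g\}$ of $\alpha^*$ joins the squares of
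$\alpha g$ and $g$. It is an edge of $\alpha^\sharp$ unless one of $g$, $\alpha g$,
$\nu g$, $\nu\alpha g$ is protected. In that case, one of the two squares lies in some
$X_{r+1}(x_i)$, so both lie in $D$.

\item[(2)] \emph{The triple $W$ is $(r,L)$-admissible for $\alpha^\sharp$.} Protected edges
are kept in $\alpha^\sharp$. An unprotected edge $\{g,\alpha g\}$ is replaced by
$\{\nu_A g,\nu_A\alpha g\}$. The square of $\nu_A g$ is reached from that of $\alpha g$ by
crossing protected edges only, and likewise for $\nu_A\alpha g$ and $g$. A nonempty chain
of such crossings stays in a single set $X_{r+1}(x_i)$. Hence in $\alpha^\sharp$, each
$W_i$ is still connected, and no two of these sets are adjacent. Finally, $W_i$ contains
$X_r(x_i)$ and has at most $L$ squares.

\item[(3)] \emph{The event $T^+(W)$ is the same for $\alpha^\sharp$ and $\alpha^*$, and the
measures $\phi_{\alpha^\sharp,p}$ and $\phi_{\alpha^*,p}$ are within a factor $q^{12M}$ of
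each other.} By (1), the black vertices that are not corners of squares of $D$ are common
to the two maps, with the same cyclic orders. Since $\alpha$ is good, they include all
endpoints of edges outside the sets $W_i$. Every other vertex carries only stubs of a
single $W_i$, and cannot take part in a tripod. This proves the first claim. Each map has
at most $6M$ such other vertices, and identifying them gives the same graph. The numbers of
clusters of any configuration thus differ by at most $6M$, which proves the second claim.
\end{itemize}

We now apply Lemma \ref{rigid} three times, for $p \in I$. For $\alpha$ and $(r,L)$, it
gives
\[
\big|f_p(\alpha)-\phi_{\alpha^*,p}(T^+(W))\big| \geq 1-12\,b_{r,L}(\alpha).
\]
For $\alpha$ and $(r',r')$, it shows that either $T^+(W)$ or its complement has
$\phi_{\alpha^*,p}$-probability at most $6\,b_{r',r'}(\alpha)$. By (3),
\[
\big|\phi_{\alpha^*,p}(T^+(W))-\phi_{\alpha^\sharp,p}(T^+(W))\big|
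\leq 6\,q^{12M}\,b_{r',r'}(\alpha).
\]
For $\alpha^\sharp$ and $(r,L)$, using (2), it gives
\[
\big|\phi_{\alpha^\sharp,p}(T^+(W))-f_p(\alpha^\sharp)\big|
\leq 12\,b_{r,L}(\alpha^\sharp).
\]

By \eqref{weights}, $\rho_R(\alpha)$ is bounded by both $\kappa_R(\alpha)$ and
$\kappa_R(\alpha^\sharp)$. Since $\alpha \mapsto \alpha^\sharp$ is a bijection,
\eqref{small} controls all three error terms. We obtain, for every $p \in I$,
\[
\big\langle \rho_R\,|f_p(\alpha)-f_p(\alpha^\sharp)|\big\rangle_n
\geq \frac{c_0}2-40\,\varepsilon.
\]
On the other hand, Lemma \ref{rigid} shows that $f_{p_1^*}-f_{p_1} \leq 12\,b_{r,L}$ for
every marked gluing. Integrating Proposition \ref{inequality} over $I$, and using
\eqref{small} again, we arrive at
\[
(p_1^*-p_1)\Big(\frac{c_0}2-40\,\varepsilon\Big) \leq 24\,C_0\,\varepsilon.
\]
The constants $p_1$, $c_0$ and $C_0$ do not depend on $\varepsilon$, so this is false for
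$\varepsilon$ small enough. Hence $p_c \geq \psd$, and Theorem \ref{main} follows from
Lemma \ref{basic}(i). \qed

\subsection{Cluster sizes at the self-dual point}

We end with the proof of Theorem \ref{tail}. We use the following result of Le Gall and
Leh\'ericy \cite{LL}. The probability that $\qua_\infty$ contains a cycle of length at most
$\varepsilon R$, separating the ball of radius $R$ from infinity, tends to $0$ with
$\varepsilon$, uniformly in $R$.

By monotonicity, we can take $p=\psd$. Let $B$ be the ball of radius $R$ in $\qua_\infty$,
and let $\varepsilon<1/8$. Suppose that every open or dual cluster meeting $B$ has fewer
than $\varepsilon R$ vertices. Open and dual clusters are nested as the vertices of a tree,
and those meeting $B$ form a finite subtree. One of them, say $\mathcal K$, is therefore
outermost: every path of $\qua_\infty$ from $B$ to infinity meets it.

Following a geodesic ray from the root, we see that $\mathcal K$ has a vertex at distance
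at least $R$. All its vertices are then at distance at least $3R/4$. Thus $\mathcal K$
contains a cycle of diagonals surrounding the ball of radius $R/2$. This yields a
separating cycle of $\qua_\infty$ with length at most $2\varepsilon R$. For $\varepsilon$
small enough, such a cycle exists with probability at most $1/4$.

Using \eqref{growth}, we deduce that for $R$ large, with probability at least $1/2$, there
is a black side $y$ with $d(o,y) \leq R+1$ and $V_{R+1}(y) \leq R^{4+o(1)}$, one of whose
endpoints lies in an open or dual cluster with at least $\varepsilon R$ vertices. The dual
configuration follows the free measure with parameter $\psd$ on the dual map. This measure
is dominated by the wired one, and the dual map is again a UIPM. Mass transport gives
\[
\frac12 \leq 2\,R^{4+o(1)}\,P\big(|C| \geq \varepsilon R\big),
\]
which is the desired bound. \qed

\end{document}
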